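\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathrm{P}}
\newcommand{\Eb}{\mathrm{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{On the Clock of the Common Noise: Fine Structure of the Loss in a Conditional McKean--Vlasov Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fine structure of the loss process in the McKean--Vlasov model of contagion with common noise, which is also the free boundary of the supercooled Stefan problem with transport noise. The classical flux condition has no meaning in this model, and our first result replaces it. There is one continuous increasing process $Y$, built from the common noise alone, such that every adapted solution satisfies $dL=\ell\,dY$ plus jumps, whatever the feedback strength and the initial condition. Off a countable set of times, the rate $\ell$ is a positive and locally H\"older continuous boundary value of the renormalised density. Our second result is the complete multifractal spectrum. Almost surely, for all $h$ at once, the Hausdorff dimension of the times at which $L$ has local exponent $h$ is given by a Legendre transform that depends only on the correlation. Both results hold globally in time, through blow-ups.
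\end{abstract}

\section{Introduction}

Our subject is the rate at which mass is lost in the conditional McKean--Vlasov problem
\begin{equation}\label{MV}\tag{MV}
\begin{cases}
X_t=X_0+\sigma B_t+\rho B^0_t-\alpha L_t,\\
L_t=\P(\tau\le t\mid B^0),\\
\tau=\inf\{t\ge0:X_t\le0\}.
\end{cases}
\end{equation}
The starting point $X_0>0$ and the Brownian motions $B$ and $B^0$ are independent, $\alpha\ge0$, $\rho\in(0,1)$ and $\sigma=\sqrt{1-\rho^2}$. Ledger and S{\o}jmark \cite{LS} introduced this problem as the limit of a contagious particle system exposed to a common noise $B^0$. They constructed global solutions and showed that the common noise can cause or prevent \emph{blow-ups}, that is, jumps of $L$. We ask how $L$ moves when it does not jump.

Let $V_t$ be the conditional density of the surviving mass. Without common noise, the answer is the Stefan condition $L'_t=\frac12\partial_xV_t(0)$. With common noise, the absorbing boundary seen by a particle is as rough as a Brownian path, and this condition breaks down. We prove two theorems on what takes its place.

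The first, Theorem \ref{thm:clock}, concerns the conditional expected maximum
\begin{equation}\label{eq:Y}
Y_t:=\E\Bigl[\,\max_{s\le t}(-\sigma B_s-\rho B^0_s)\Bigm|B^0\Bigr]
\end{equation}
and the profile
\begin{equation}\label{eq:H}
H_t(x):=\P\bigl(x+\sigma B_s>\rho(B^0_t-B^0_{t-s})\text{ for all }s\le t\bigm|B^0\bigr).
\end{equation}
Neither involves $\alpha$, $X_0$ or $L$. We show that every adapted solution obeys the \emph{renormalised Stefan condition}
\begin{equation}\label{eq:stefan}
L_t=\int_0^t\ell_s\,dY_s+\sum_{s\le t}\Delta L_s,\qquad \ell_s=\lim_{x\downarrow0}\frac{V_s(x)}{H_s(x)},
\end{equation}
where $\ell$ exists, and is positive and locally H\"older continuous, on an open set of times with countable complement. Thus all solutions run on the same clock.

The second, Theorem \ref{thm:spectrum}, describes how uneven this clock is. There are constants $\frac12<h_-<1<h_+<\infty$ and a concave function $D$, depending only on $\rho$, such that almost surely
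\[
\dim\bigl\{t:L_{t+r}-L_{t-r}=r^{h+o(1)}\text{ as }r\downarrow0\bigr\}=D(h)\qquad\text{for all }h\in[h_-,h_+].
\]
Other exponents occur at no more than countably many times. The function $D$ is a Legendre transform of the moment exponents for the survival of one Brownian motion above another.

\begin{rem}[Stochastic evolution equation]
Between jumps, the density formally solves
\[
dV_t=\tfrac12\partial^2_{xx}V_t\,dt-\rho\,\partial_xV_t\,dB^0_t+\alpha\,\partial_xV_t\,dL_t .
\]
It is suggested in \cite[Remark 1.1]{LS} that $L$ should neither be absolutely continuous nor be an integral against an exogenous driver. Corollary \ref{cor:singular} confirms the first expectation for every $\alpha$. Contrary to the second, \eqref{eq:stefan} turns the last term into $\alpha\ell_t\,\partial_xV_t\,dY_t$, with $Y$ exogenous and $\ell_t$ a boundary value of $V_t/H_t$.
\end{rem}

\subsection{Applications and related literature}

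In models of systemic risk \cite{HLS,LS}, the measure $dL$ records the timing of defaults. For integrate-and-fire networks \cite{BH,DIRT} it records the spikes, and its density is called the firing rate. In the supercooled Stefan problem with transport noise \cite{LS2}, $\alpha L$ is the freezing front. That paper proposes to picture the front as something like Minkowski's question-mark function. Our results justify the picture, since the front is strictly increasing, singular and multifractal. They also identify $\ell$ as the quantity which plays the part of a default intensity or a firing rate.

\subsubsection*{Results on regularity}

For $\rho=0$, the regularity of $L$ through blow-ups was established by Delarue, Nadtochiy and Shkolnikov \cite{DNS}, and for general initial densities by Mu\~noz \cite{Munoz}. For $\rho>0$ and $\alpha>0$, the papers \cite{LS,LS2} give existence, together with criteria for continuity and for jumps.

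More is known in the linear case $\alpha=0$. Krylov \cite{Kry03} proved that a Brownian path is a regular boundary for the heat equation, and Gerencs\'er \cite{Ger} obtained H\"older continuity up to the boundary for general stochastic PDEs. The support of the parabolic measure on a Brownian path was studied by Burdzy and Nualart \cite{BN}. Krylov \cite{Kry16} showed that the conditional law of an exit time is singular if the observed noise is strong enough, and Benjamini and Shamov \cite{BS} proved singularity for every correlation. Mallein and Mi{\l}o\'s \cite{MM} showed that survival above a frozen Brownian wall has an almost sure exponent. In our terms, this describes the boundary at one fixed time. We know of no earlier comparison of solutions with different feedback strengths as in \eqref{eq:stefan}, nor of a computation of the spectrum, even for $\alpha=0$.

Several of our tools come from this literature. Lemma \ref{lem:decay} is Krylov's square root law argument \cite{Kry03}. Counting sign changes is Sturm's method, and related counts and mass balance estimates are used in \cite{DNS}. The FKG inequality and log-concavity were applied to Brownian walls in \cite{MM}, and the Cameron--Martin treatment of a perturbed wall goes back to Novikov \cite{Nov}. The rate function is built in the manner of Ruelle and Lanford \cite{Lan}. Reaching all exponents at once by slowly varying inhomogeneous cascades is an idea from the work of Attia and Barral \cite{AB} on branching random walks.

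\subsection{Overview of the paper}

Section \ref{sec:clock} proves the renormalised Stefan condition, which reduces the local study of $L$ to that of $Y$. Section \ref{sec:spectrum} computes the spectrum. Section \ref{sec:aux} contains the proofs of two auxiliary lemmas. We keep to constant coefficients, and we neither use nor prove uniqueness for \eqref{MV}.

\section{On the rate of loss}\label{sec:clock}

We read \eqref{MV} path by path. The symbols $\P,\E$ refer from now on to the common noise, while $\Pb,\Eb$ refer to $B$ with the common noise frozen. The initial condition may be any non-zero measure $\nu_0$ on $(0,\infty)$ with $\sup_x\nu_0([x,x+1])<\infty$. Given a path of $B^0$, a \emph{solution} is a finite increasing c\`adl\`ag function $L$ with $L_0=0$ and
\[
L_t=\int\Pb(\tau^x\le t)\,\nu_0(dx),\qquad t\ge0,
\]
where $\tau^x$ is the first time at which $X^x:=x+\sigma B+\rho B^0-\alpha L$ is non-positive. We write $\nu_t=\int\Pb(X^x_t\in\cdot\,,\,t<\tau^x)\nu_0(dx)$, and $V_t$ for its density.

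Allowing infinite mass has two benefits. The pair $(Y,H)$ in \eqref{eq:Y}--\eqref{eq:H} is then the pair $(L,V)$ for $\alpha=0$ and Lebesgue measure $\nu_0$. Also, replacing a probability measure by the sum of its translates by $0,1,2,\ldots$ gives the non-leaky integrate-and-fire model, in which particles are reset rather than absorbed (compare \cite{DIRT}).

We call a solution \emph{stable} if, for each $t>0$,
\begin{equation}\label{eq:stable}
\alpha\nu_t((0,x))<x\qquad\text{for arbitrarily small }x>0 .
\end{equation}
By the next lemma, proved in Section \ref{sec:aux}, this covers the solutions constructed in \cite{LS,LS2}, including the relaxed limit points of the particle system.

\begin{lem}[Stability]\label{lem:stable}
A solution is stable if it obeys the minimal jump rule $\Delta L_t=\inf\{x>0:\nu_{t-}([0,\alpha x])<x\}$ at all $t>0$. Any solution adapted to a filtration in which $B^0$ is a Brownian motion is almost surely stable, whatever its jumps.
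\end{lem}

\subsection{The common noise as a clock}

\begin{thm}[Renormalised Stefan condition]\label{thm:clock}
Fix $\rho\in(0,1)$. For almost every path of $B^0$, the following holds for all $\alpha\ge0$, all $\nu_0$ and all stable solutions $L$. There is an open set $\cR\subseteq(0,\infty)$ with countable complement, equal to $(0,\infty)$ if $\alpha=0$, such that:
\begin{itemize}
\item[(i)] near each point of $\cR$, $L$ is H\"older continuous with an exponent greater than $\frac12$;
\item[(ii)] $V_t(x)/H_t(x)$ extends to a strictly positive and locally H\"older continuous function on $\cR\times[0,1]$;
\item[(iii)] its boundary value $\ell_t$ at $x=0$ satisfies \eqref{eq:stefan} for all $t\ge0$.
\end{itemize}
\end{thm}

In particular, the continuous parts of the measures $dL$ are all mutually absolutely continuous. Statements about null sets therefore pass from the linear problem to the nonlinear one. Here is an example.

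\begin{cor}[No classical rate]\label{cor:singular}
Almost surely, every stable solution is strictly increasing and has $L'_t=0$ for Lebesgue-almost every $t$.
\end{cor}

\begin{proof}
For $\alpha=0$ and a Dirac initial condition, $dL$ is almost surely singular with respect to Lebesgue measure \cite[Thm.~3.1]{BS}. By Theorem \ref{thm:clock}, the same is true of $dY$, and then of every $dL$. It is clear from \eqref{eq:Y} that $Y$ is strictly increasing, and hence so is $L$.
\end{proof}

Part (i) of the theorem is proved in Section \ref{subsec:regular}, and parts (ii) and (iii) in Section \ref{subsec:harnack}.

\subsection{Walls and the square root law}

We divide the space variable by $\sigma$ and rename $\alpha$, $\nu_0$, $V$, $Y$ and $H$ accordingly. This affects none of our statements. A particle is now absorbed when $x+B$ falls to the level
\[
f:=g+\alpha L,\qquad\text{where}\quad g:=-\beta B^0,\quad\beta:=\rho/\sigma .
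\]
Since $f$ only jumps upwards, it is upper semicontinuous, and $O=\{(t,y):t>0,\ y>f(t)\}$ is open. Put $u(t,y)=V_t(y-f(t))$ on $O$ and $u=0$ elsewhere. We use the version given by the Gaussian kernel times the survival probability of the Brownian bridge, integrated against $\nu_0$. Then $u\le C(1+t^{-1/2})$. On $O$, the function $u$ is a positive solution of $\partial_tu=\frac12\partial^2_{yy}u$, and so it is real analytic in $y$. By the Markov property and time reversal of the bridge,
\begin{equation}\label{eq:mart}
s\longmapsto u(t-s,y+B_s)\,\mathbf 1_{\{y+B_v>f(t-v)\text{ for all }v\le s\}}
\end{equation}
is a bounded right-continuous martingale on $[0,r]$ for each $r<t$. The forward Markov property gives, for $0<s<t$,
\begin{equation}\label{eq:balance}
L_t-L_s=\Eb\int_0^{\Sigma^f_{s,t}}V_s(x)\,dx,\qquad\Sigma^f_{s,t}:=\max_{v\in[s,t]}\bigl(f(v)-f(s)-B_{v-s}\bigr).
\end{equation}
The same holds with $(Y,H,g)$ in place of $(L,V,f)$.

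A \emph{wall} is a function $w:[0,T]\to[-\infty,\infty)$ that is bounded above. If $x$ exceeds the supremum of $w$ on a neighbourhood of time $0$, we set
\[
Q_T(x,w):=\Pb(x+B\ge w\text{ on }[0,T])>0,
\]
and we let $\Pb^T_{x,w}$ be the law of $Z=x+B$ conditioned on this event. The following facts are proved in Section \ref{sec:aux}.

\begin{lem}[Brownian motion above a wall]\label{lem:wall}\leavevmode
\begin{itemize}
\item[(i)] The law $\Pb^T_{x,w}$ is stochastically increasing in $x$ and $w$. In particular, the events of staying above given walls are positively correlated.
\item[(ii)] The endpoints $Z_T$ under $\Pb^T_{x,w}$ and $\Pb^T_{x',w'}$ can be coupled to differ by at most $|x-x'|\vee\|w-w'\|_\infty$.
\item[(iii)] $Q_T(x,w)$ is log-concave in $(x,w)$, and it is unchanged if $\ge$ is replaced by $>$.
\item[(iv)] With $w^*(s):=\sup_{[0,s\wedge T]}w^+$, we have
\[
\Eb^T_{0,w}[Z_s^+]\le8\sqrt s+\sum_{k\ge0}4^{-k}w^*(4^{k+1}s),\qquad 0<s\le T.
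\]
\end{itemize}
\end{lem}

Extend $B^0$ to a two-sided Brownian motion, and let $w_t(s):=g(t-s)-g(t)$ be the wall seen backwards from time $t$. Thus $H_t(x)=Q_t(x,w_t)$. We measure a continuous wall $w$ scale by scale through
\begin{equation}\label{eq:mA}
m_l(w):=2^l\osc\bigl(w;[4^{-l-1},4^{-l}]\bigr),\qquad A^{i,j}_k(w):=1+\sum_{i\le l<j}2^{-|l-k|}m_l(w),
\end{equation}
where $\osc$ is the maximum minus the minimum. We abbreviate $A_k(t):=A_k^{0,\infty}(w_t)$, so that
\begin{equation}\label{eq:oscA}
\osc\bigl(g;[t-4^{-k},t]\bigr)\le A_k(t)2^{-k}.
\end{equation}

\begin{lem}[The good event]\label{lem:good}
There are a constant $C_0=C_0(\rho)$ and an event $\Omega_0$ of probability one on which, for each $T$, there exist $C$ and $n_0$ such that
\begin{gather}
|g(t)-g(s)|\le C\sqrt{|t-s|\log(1/|t-s|)}\qquad(s,t\in[-1,T],\ |t-s|\le\tfrac12),\label{G1}\\
\sum_{k\le n}A_k(t)^2\le C_0n\qquad(t\in[0,T],\ n\ge n_0),\label{G2}\\
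\sum_{s\in4^{-n}\mathbb Z\cap(0,T]}H_s(n2^{-n})\le n^32^n\qquad(n\ge n_0).\label{G3}
\end{gather}
\end{lem}

\begin{proof}
The first bound is L\'evy's modulus of continuity. For fixed $t$, the variables $m_l=m_l(w_t)$ are i.i.d.\ with Gaussian tails, so
\begin{equation}\label{eq:mtail}
\P\Bigl(\sum_{l<n}m_l^2>Rn\Bigr)\le e^{-(cR-C)n}.
\end{equation}
Take $R$ large, and apply the Borel--Cantelli lemma to a grid of mesh $4^{-n}n^{-2}$. By \eqref{G1}, for large $n$, moving $t$ to the grid changes each $m_l$ with $l<n$ by at most $1$. Hence $\sum_{l<n}m_l^2\le(2R+2)n$ for all $t\le T$ and all large $n$. Since $A_k^2\le4(1+\sum_l2^{-|l-k|}m_l^2)$, this gives \eqref{G2}. Finally, $\E H_s(x)\le x/\sqrt s$ by the reflection principle. The sum in \eqref{G3} therefore has mean at most $2\sqrt Tn2^n$, and the Borel--Cantelli lemma applies again.
\end{proof}

For the rest of Section \ref{sec:clock}, we fix a path in $\Omega_0$ and a stable solution. The constants $c,C>0$ may depend on these and on the compact time interval in question.

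\begin{lem}[Decay at the boundary]\label{lem:decay}
Let $t\in[t_0,T]$ and $4^{-k_0}\le t_0/2$, with $k_0\ge0$. Suppose that $\alpha(L_t-L_{t-4^{-k}})\le KA_k(t)2^{-k}$ for all $k\ge k_0$. Then $V_t(x)\le Cx^\kappa$ for all $x>0$, where $\kappa=\kappa(\rho,K)\in(0,1)$, and $C$ depends on $t$ only through $t_0,T,k_0,K$.
\end{lem}

\begin{proof}
Let $x\le2^{-n}$. By \eqref{eq:mart}, $V_t(x)$ is at most a constant times the probability that $x+B_s>f(t-s)-f(t)$ for all $s\le4^{-k_0}$. By \eqref{eq:oscA}, this wall is at least $-(1+K)A_k(t)2^{-k}$ on $[0,4^{-k}]$.

Let $T_k$ be the minimum of $4^{-k}$ and the hitting time of $2^{-k}$ by $x+B$. Suppose that $k_0\le k<n$ and $A_k(t)^2\le2C_0$. At time $T_{k+1}\le4^{-k-1}$, the path is at or below $2^{-k-1}$. By scaling, it has conditional probability at least $c(\rho,K)>0$ of being at or below $-(1+K)\sqrt{2C_0}\,2^{-k}$ at some time in $[T_{k+1},T_k]$, in which case it is absorbed. By \eqref{G2}, at least $n/2-k_0$ indices $k$ qualify when $n\ge n_0$. The survival probability is thus at most $(1-c)^{n/2-k_0}$.
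\end{proof}

\subsection{Regular times}\label{subsec:regular}

Call $t>0$ \emph{subcritical} if there are $\theta<1$ and $\eta>0$ such that $\alpha V_s(x)\le\theta$ whenever $|s-t|<\eta$ and $0<x<\eta$. We define $\cR$ to be the set of subcritical times at which $L$ is continuous. If $\alpha=0$, then $\cR=(0,\infty)$ by \eqref{eq:balance}.

\begin{prop}[Local regularity]\label{prop:regular}
Each point of $\cR$ has a compact neighbourhood $J$ such that $L$ is H\"older continuous on $J$ with exponent $\frac12+\varepsilon$, for some $\varepsilon\in(0,\frac14)$, and $V$ is H\"older continuous on $J\times(0,\infty)$. In particular, $\cR$ is open. If $\alpha=0$, then $\varepsilon$ depends only on $\rho$.
\end{prop}

\begin{proof}
Choose $J$ so small that $\osc(f;J)\le\eta/2$ and $\alpha V_s\le\theta$ on $(0,\eta)$ for $s\in J$. Let $s<t$ lie in $J$, and write $\Sigma=\Sigma^f_{s,t}$ and $\omega=\osc(g;[s,t])+\sqrt{t-s}$. From \eqref{eq:balance},
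\[
\alpha(L_t-L_s)\le\theta\,\Eb\Sigma+C\,\Eb(\Sigma-\eta)^+\le\theta\alpha(L_t-L_s)+C\omega .
\]
Hence $\alpha(L_t-L_s)\le C\omega$. After shrinking $J$, Lemma \ref{lem:decay} yields $V_s(x)\le Cx^\kappa$ for $s\in J$. Returning to \eqref{eq:balance} and using \eqref{G1}, we get
\[
L_t-L_s\le C\,\Eb\Sigma^{1+\kappa}\le C\omega^{1+\kappa}\le C(t-s)^{1/2+\kappa/4}.
\]

In particular, $f$ is $\frac13$-H\"older on $J$. Shrink $J$ once more. A point at height $x\le1$ above $f$ is then the centre of a parabolic cylinder of radius $cx^{3/2}$ inside $O$. Interior estimates give $|\partial_yu|\le C(x\wedge1)^{-3/2}$ and $|\partial_tu|\le C(x\wedge1)^{-3}$ at height $x$. Consider two points $(t,x)$ and $(t',x')$ at a small distance $\delta$. If $x\le\delta^{1/6}$, both values of $V$ are at most $C\delta^{\kappa/6}$. Otherwise, the derivative bounds show that they differ by at most $C(\delta^{1/3}\delta^{-1/4}+\delta\,\delta^{-1/2})$.
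\end{proof}

Stability enters only through the next result.

\begin{prop}[Countably many exceptions]\label{prop:countable}
The set $(0,\infty)\setminus\cR$ is countable.
\end{prop}

\begin{proof}
We may assume $\alpha>0$. Fix $t>0$. We show that all times in some interval $(t,t+\delta)$ are subcritical. The times which are not subcritical are then isolated from the right, so they are countable, as are the jump times.

\textbf{Step 1.} We claim that $v:=u-\alpha^{-1}$ does not take both signs in every right-neighbourhood of $f(t)$ at time $t$. By \eqref{eq:stable} and analyticity, there is $y_1>\max_{[0,t]}f$ with $v(t,y_1)\ne0$. Choose $t_0<t$ such that $v(\cdot,y_1)$ has no zero on $[t_0,t]$ and $L$ is differentiable at $t_0$. Lemma \ref{lem:decay} applies at $t_0$, so $v(t_0,\cdot)<0$ near $f(t_0)$. By analyticity, $v(t_0,\cdot)$ has a finite number $N$ of zeros in $(f(t_0),y_1]$.

Suppose the claim fails. Then there are points $z_1<\dots<z_n$ in $(f(t),y_1)$, with $n>N+1$, at which $v(t,\cdot)$ alternates in sign, such that $v(t,z_1)>0$ and $v(t,z_n)v(t,y_1)<0$. Start the martingale \eqref{eq:mart} from $z_i$ and subtract $\alpha^{-1}$. By optional stopping, the result keeps its strict initial sign throughout $[0,t-t_0]$ with positive probability. Choose one path $\gamma_i$ of $z_i+B$ for which this happens.

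Until some path is absorbed, neighbouring paths cannot meet, as $v$ has opposite signs along them. The first absorption would therefore also absorb $\gamma_1$, which is impossible because its martingale stays positive. So no path is absorbed, and the paths remain strictly ordered. Moreover, $\gamma_n$ cannot reach $y_1$, where $v$ has the other sign. The endpoints of the paths now force $n-1>N$ zeros of $v(t_0,\cdot)$ in $(f(t_0),y_1)$, a contradiction.

\textbf{Step 2.} By Step 1 and \eqref{eq:stable}, there is $d>0$ with $u(t,\cdot)\le\alpha^{-1}$ on $(-\infty,f(t)+3d)$. Recall also that $u(t,\cdot)=0$ on $(-\infty,f(t)]$. For $s>t$ and $y\le f(t)+d$, it follows that
\[
u(s,y)\le\Eb\,u(t,y+B_{s-t})\le\alpha^{-1}-\alpha^{-1}\Pb(B_{s-t}\le-d)+C\,\Pb(B_{s-t}\ge2d).
\]
The right-hand side is continuous in $s$, and it is strictly less than $\alpha^{-1}$ when $s-t$ is small. By right-continuity, $f(s)\le f(t)+d/2$ when $s-t$ is small. Such times $s$ are therefore subcritical.
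\end{proof}

\subsection{A boundary Harnack principle for two walls}\label{subsec:harnack}

The functions $V$ and $H$ are defined by different walls. Near a point of $\cR$, however, the difference of these walls is dominated by a Cameron--Martin path, and this is enough to compare them.

\begin{prop}[Boundary Harnack principle]\label{prop:harnack}
Each point of $\cR$ has a compact neighbourhood $J'$ such that $\log(V_t(x)/H_t(x))$ is H\"older continuous on $J'\times(0,1]$.
\end{prop}

\begin{proof}
Take $J$ and $\varepsilon$ from Proposition \ref{prop:regular}, applied to both $(L,V)$ and $(Y,H)$. Choose $J'$ and $r_0\le1$ with $[t-r_0,t]\subseteq J$ for all $t\in J'$. Set $\tilde w_t(s)=f(t-s)-f(t)$. On $[0,r_0]$,
\begin{equation}\label{eq:sandwich}
w_t-\psi\le\tilde w_t\le w_t,\qquad\text{where}\quad\psi(s):=Cs^{1/2+\varepsilon}.
\end{equation}
For $r\le r_0$, the martingale \eqref{eq:mart} gives
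\[
V_t(x)=Q_r(x,\tilde w_t)\,\mathcal V_r(t,x),\qquad\mathcal V_r(t,x):=\Eb^r_{x,\tilde w_t}\bigl[V_{t-r}(Z_r-\tilde w_t(r))\bigr].
\]
Likewise, $H_t(x)=Q_r(x,w_t)\mathcal H_r(t,x)$. All estimates below are uniform in $(t,x)\in J'\times(0,1]$.

\textbf{Step 1.} We compare the two survival probabilities. The function $\lambda\mapsto\log Q_r(x,w_t-\lambda\psi)$ is concave by Lemma \ref{lem:wall}(iii). By the Cameron--Martin formula and integration by parts, its derivative at $0$ equals
\[
\Eb^r_{0,w_t-x}\Bigl[\psi'(r)Z_r-\int_0^r\psi''(s)Z_s\,ds\Bigr].
\]
Here $\psi'\ge0$ and $\psi''\le0$. Since $w_t(s)-x\le Cs^{(1-\varepsilon)/2}$, Lemma \ref{lem:wall}(iv) bounds the mean of $Z_s^+$ by $Cs^{(1-\varepsilon)/2}$. The derivative is thus at most $Cr^{\varepsilon/2}$. By concavity and \eqref{eq:sandwich},
\begin{equation}\label{eq:CM}
0\le\log Q_r(x,\tilde w_t)-\log Q_r(x,w_t)\le Cr^{\varepsilon/2}.
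\end{equation}

\textbf{Step 2.} We show that $\mathcal V_r\ge cr^C$ for $r=4^{-n}\le r_0$. Let $M\ge1$ bound all the walls $|\tilde w_t|$ on $[0,r_0]$. By Lemma \ref{lem:wall}(i), the law $\Pb^{r_0}_{x,\tilde w_t}$ dominates that of $B$. It is dominated by that of $M+1+B$ conditioned to stay above $M$, an event of probability at least $\frac12$. For large $M'$, the final height $Z_{r_0}-\tilde w_t(r_0)$ therefore lies in $[1,M']$ with probability at least $c$. As $V$ is positive and continuous on $J\times[1,M']$, we get $\mathcal V_{r_0}\ge c$. Positive correlation, together with \eqref{eq:sandwich}, \eqref{eq:oscA} and \eqref{G2}, now gives
\begin{align*}
\mathcal V_r=\mathcal V_{r_0}\frac{Q_{r_0}(x,\tilde w_t)}{Q_r(x,\tilde w_t)}
&\ge c\prod_{k<n}\Pb\bigl(B\ge A_k(t)2^{-k}\text{ on }[4^{-k-1},4^{-k}]\bigr)\\
&\ge c\exp\Bigl(-C\sum_{k<n}A_k(t)^2\Bigr)\ge cr^C .
\end{align*}
The same argument applies to $\mathcal H_r$.

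\textbf{Step 3.} Take $(t,x)$ and $(t',x')$ at a small distance $\delta$. Then $\|\tilde w_t-\tilde w_{t'}\|_\infty\le C\delta^{1/3}$. By Lemma \ref{lem:wall}(ii) and the H\"older continuity of $V$, there is $\gamma>0$ with $|\mathcal V_r(t,x)-\mathcal V_r(t',x')|\le C\delta^\gamma$, uniformly in $r$. The same is true of $\mathcal H_r$. In view of \eqref{eq:CM} and Step 2, the two values of $\log(V/H)$ differ by at most
\[
Cr^{\varepsilon/2}+Cr^{-C}\delta^\gamma .
\]
Choosing $r$ comparable to a small power of $\delta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clock}]
Only (iii) remains. Work in an interval $J'$ as above, and let $\gamma>0$ be a H\"older exponent of $V/H$. Put $\delta=4^{-n}$ and $z=n2^{-n}$. For $[s,s+\delta]\subseteq J'$, the variables in \eqref{eq:balance} satisfy
\[
0\le\Sigma^f_{s,s+\delta}-\Sigma^g_{s,s+\delta}\le C\delta^{1/2+\varepsilon}
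\qquad\text{and}\qquad
\Eb\bigl[\Sigma^f_{s,s+\delta};\,\Sigma^f_{s,s+\delta}>z\bigr]\le Ce^{-cn^2},
\]
the second by \eqref{G1}. On $(0,z]$, we have $|V_s-\ell_sH_s|\le Cz^\gamma H_s$ and $V_s\le CH_s(z)$, since $H_s$ is increasing. Comparing \eqref{eq:balance} for $L$ and for $Y$, we obtain
\[
\bigl|L_{s+\delta}-L_s-\ell_s(Y_{s+\delta}-Y_s)\bigr|\le Cz^\gamma(Y_{s+\delta}-Y_s)+C\delta^{1/2+\varepsilon}H_s(z)+Ce^{-cn^2}.
\]
Sum over $s\in\delta\mathbb Z$. By \eqref{G3}, the total error is at most $C(z^\gamma+n^3\delta^\varepsilon+4^ne^{-cn^2})$, which tends to zero. Hence $dL=\ell\,dY$ on the interior of $J'$, and so on $\cR$. The complement of $\cR$ is countable. It carries no $dY$-mass, since $Y$ is continuous, and its $dL$-mass consists of the jumps.
\end{proof}

\section{From survival probabilities to the spectrum}\label{sec:spectrum}

\subsection{The multifractal spectrum}

Let $\underline h_L(t)$ and $\overline h_L(t)$ be the lower and upper limits of
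\[
\frac{\log(L_{t+r}-L_{t-r})}{\log r}\qquad\text{as }r\downarrow0 .
\]
Their level sets are governed by the moments of the conditional survival probability
\[
p(T):=\Pb\bigl(\sigma B_s+\rho(B^0_s-B^0_1)\ge0\text{ for all }s\in[1,T]\bigr).
\]
With $q_*:=1-\rho^{-2}<0$, we set
\begin{equation}\label{eq:zeta}
\zeta(q):=-\lim_{T\to\infty}\frac{\log\E[p(T)^q]}{\log T},\qquad
D(h):=\inf_{q>q_*}\bigl\{1+q(h-\tfrac12)-\zeta(q)\bigr\}.
\end{equation}
We write $\dim$ for Hausdorff dimension, with $\dim\emptyset=0$.

\begin{thm}[Multifractal spectrum]\label{thm:spectrum}
Fix $\rho\in(0,1)$.
\begin{itemize}
\item[(i)] The limit $\zeta(q)$ exists and is finite for all $q>q_*$. The concave function $D$ has maximum $1$, and $\{D\ge0\}=[h_-,h_+]$ with $\frac12<h_-<1<h_+<\infty$.
\end{itemize}
For almost every path of $B^0$, the following hold for all $\alpha\ge0$, all $\nu_0$ and all stable solutions.
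\begin{itemize}
\item[(ii)] For every $h\in[h_-,h_+]$ and every non-empty open interval $J\subseteq(0,\infty)$,
\[
\dim\{t\in J:\underline h_L(t)=\overline h_L(t)=h\}=D(h).
\]
The sets $\{t\in J:\underline h_L(t)=h\}$ and $\{t\in J:\overline h_L(t)=h\}$ have the same dimension.
\item[(iii)] At every $t\in\cR$, both exponents lie in $[h_-,h_+]$. The lower and upper limits of $\log V_t(x)/\log x$ as $x\downarrow0$ are $2\underline h_L(t)-1$ and $2\overline h_L(t)-1$.
\end{itemize}
\end{thm}

The proof is completed in Section \ref{subsec:dim}. We have no closed formula for $\zeta$ in general, but its values at the integers can be identified.

\begin{prop}[Integer moments]\label{prop:integer}
We have $\zeta(1)=\frac12$. For $k\ge2$, consider the cone in $\mathbb R^k$ bounded by $k$ hyperplanes whose inward unit normals have pairwise inner products $\rho^2$. If $\lambda_k$ is the first Dirichlet eigenvalue of its intersection with the unit sphere, then
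\[
\zeta(k)=\tfrac12\Bigl(\sqrt{\lambda_k+(k/2-1)^2}-(k/2-1)\Bigr).
\]
In particular, $\zeta(2)=\pi/(2\arccos(-\rho^2))<1$.
\end{prop}

\begin{proof}
The moment $\E[p(T)^k]$ is the probability that $k$ Brownian motions with pairwise correlation $\rho^2$, started from independent Gaussian points, stay positive for time $T-1$. A linear map turns the orthant into the stated cone. From a fixed interior point, the survival probability is of exact order $T^{-\zeta(k)}$ with $\zeta(k)$ as stated. This is \cite{BaS} for $k\ge2$ and the reflection principle for $k=1$. By monotonicity and scaling, the survival probability from $x$ is at most $C(1+|x|)^{2\zeta(k)}T^{-\zeta(k)}$ for $T\ge2$. Averaging over the starting point therefore preserves the exponent. For $k=2$, the cone is a wedge of angle $\arccos(-\rho^2)$.
\end{proof}

\subsection{Preliminary estimates}

Let $w$ be continuous on $[0,1]$. For integers $0\le i<j$ and $r=4^{-j}$, define
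\begin{gather*}
Q_{i,j}(x):=\Pb\bigl(x+B_s-B_r\ge w(s)-w(r)\text{ for all }s\in[r,4^{-i}]\bigr),\\
p_{i,j}:=\Eb\,Q_{i,j}(B_r),\qquad F_{i,j}:=-\log_4p_{i,j},\qquad S_{i,j}:=A^{i,j}_i+A^{i,j}_j,
\end{gather*}
and put $F_n=F_{0,n}$. These quantities depend only on the increments of $w$ over $[4^{-j},4^{-i}]$, which we call the \emph{block} $(i,j)$. The number $S_{i,j}$ measures the roughness of $w$ near the two ends of the block. By scaling, $p_{0,n}(w_t)$ has the law of $p(4^n)$. The constants in the next two lemmas are absolute.

\begin{lem}[Survival profile]\label{lem:profile}
With $A=A^{i,j}_j$ and $r=4^{-j}$, we have for all $x\ge0$ that
\[
\tfrac12Q_{i,j}(x)\le\Eb\,Q_{i,j}(x+B_r)\le p_{i,j}\,e^{8Ax/\sqrt r}.
\]
Moreover, $Q_{i,j}(x)\ge\frac12p_{i,j}$ for $x\ge16A\sqrt r$.
\end{lem}

\begin{proof}
Condition $B$ to stay above the wall which equals $-\infty$ on $[0,r)$ and $w-w(r)$ on $[r,4^{-i}]$. Then $B_r\ge0$, with conditional mean $\mu=\Eb[B_rQ_{i,j}(B_r)]/p_{i,j}$. Lemma \ref{lem:wall}(iv) gives
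\[
\mu\le8\sqrt r+\sum_{i\le l<j}2^{-l}m_l\sum_{k\ge j-l-1}4^{-k}\le8A\sqrt r .
\]
The function $x\mapsto\Eb\,Q_{i,j}(x+B_r)$ is log-concave, with logarithmic derivative $\mu/r$ at $0$. This proves the second inequality, and the first holds because $Q_{i,j}$ is increasing. Finally, Markov's inequality under the conditioned law gives $\frac12p_{i,j}\le\Eb[Q_{i,j}(B_r);B_r\le2\mu]\le Q_{i,j}(2\mu)$.
\end{proof}

Applying the lemma with $x=2\|w-w'\|_\infty$, we see that
\begin{equation}\label{eq:Flip}
|F_{i,j}(w)-F_{i,j}(w')|\le C\bigl(A^{i,j}_j(w)+A^{i,j}_j(w')\bigr)2^j\|w-w'\|_\infty .
\end{equation}

\begin{lem}[Almost additivity]\label{lem:additive}
For $i<k<j$,
\begin{equation}\label{eq:add}
|F_{i,j}-F_{i,k}-F_{k,j}|\le C(A^{i,j}_k)^2 .
\end{equation}
For $n_0<\dots<n_N$ and $S_i:=S_{n_{i-1},n_i}$, we have
\begin{equation}\label{eq:concat}
A^{n_0,n_N}_{n_j}\le2\sum_{i=1}^N2^{-|i-j|}S_i,\qquad
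\Bigl|F_{n_0,n_N}-\sum_{i=1}^NF_{n_{i-1},n_i}\Bigr|\le C\sum_{i=1}^NS_i^2 .
\end{equation}
Finally, $0\le F_{i,j}\le C\sum_{i\le l<j}(1+m_l^2)$.
\end{lem}

\begin{proof}
Put $r=4^{-k}$ and $A=A^{i,j}_k$, so that $\osc(w;[4^{-j},r])\le A\sqrt r$. Let $Z$ be $B$ conditioned to stay above $w-w(4^{-j})$ on $[4^{-j},r]$. The Markov property gives
\[
p_{i,j}=p_{k,j}\,\Eb\,Q_{i,k}\bigl(Z_r-w(r)+w(4^{-j})\bigr).
\]
Since $Z$ dominates $B$, Lemma \ref{lem:profile} bounds the expectation from below by $\frac12p_{i,k}\Pb(B_1\ge17A)$. On the other hand, $Z$ is dominated by $(A+1)\sqrt r+B$ conditioned to stay above $A\sqrt r$ on $[0,r]$, an event of probability at least $\frac12$. The expectation is therefore at most $4p_{i,k}\Eb\,e^{8A(2A+1+B_1)}$. This proves \eqref{eq:add}.

The first part of \eqref{eq:concat} follows by splitting the sum in \eqref{eq:mA} into blocks. For the second, apply \eqref{eq:add} at each junction and use the first part with the Cauchy--Schwarz inequality. The last claim follows by taking blocks of length one, because $p_{l,l+1}\ge\Pb(B\ge m_l\text{ on }[\frac14,1])\ge e^{-C(1+m_l^2)}$.
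\end{proof}

We can now read off the local exponents of the clock from the backward wall. Call integers $n_j\uparrow\infty$ \emph{admissible} for $t$ if $n_{j+1}/n_j\to1$ and $A_{n_j}(t)^2=o(n_j)$. On $\Omega_0$, every $t$ has an admissible sequence: by \eqref{G2}, it suffices to minimise $A_n(t)$ over $j^2\le n<(j+1)^2$.

\begin{prop}[Local exponents]\label{prop:local}
On $\Omega_0$, let $t\in(0,1)$ and let $(n_j)$ be admissible for $t$. Let $\underline a$ and $\overline a$ be the lower and upper limits of $F_{n_j}(w_t)/n_j$. These are finite, and
\[
\underline h_Y(t)=\tfrac12+\underline a,\qquad\overline h_Y(t)=\tfrac12+\overline a .
\]
The lower and upper limits of $\log H_t(x)/\log x$ as $x\downarrow0$ are $2\underline a$ and $2\overline a$.
\end{prop}

\begin{proof}
Finiteness follows from Lemma \ref{lem:additive} and \eqref{G2}. Fix $i$ with $4^{-i}\le t$. Let $n$ be large, $r=4^{-n}$ and $A=A_n(t)$. For the wall $w_t$, we have $Q_{0,n}\le H_{t-r}\le Q_{i,n}$ on $(0,\infty)$, and $p_{i,n}\le Cp_{0,n}$ by \eqref{eq:add}. Here and below, $C$ may depend on $t$. Lemma \ref{lem:profile} gives
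\begin{equation}\label{eq:Hprofile}
\tfrac12p_{0,n}\mathbf 1_{\{x\ge16A\sqrt r\}}\le H_{t-r}(x)\le Cp_{0,n}e^{8Ax/\sqrt r}.
\end{equation}
Let $\Sigma=\Sigma^g_{t-r,\,t+r/n^2}$. By \eqref{eq:oscA} and \eqref{G1},
\[
-A\sqrt r-B_r\le\Sigma\le(A+1)\sqrt r+\max_{[0,2r]}(-B).
\]
Inserting these bounds in \eqref{eq:balance}, we find that
\[
2^{-n}p_{0,n}e^{-CA^2}\le Y_{t+r/n^2}-Y_{t-r}\le2^{-n}p_{0,n}e^{CA^2}.
\]
The first claim follows on taking $n=n_j$, since $Y$ is increasing and $n_{j+1}/n_j\to1$.

Next, use \eqref{eq:mart} over a time $r$ together with \eqref{eq:Hprofile}. The upper bound gives $H_t(\sqrt r)\le p_{0,n}e^{CA^2}$. Since $A\le\sqrt{C_0n}$, restricting to the event $\{B\ge-\sqrt r\text{ on }[0,r]\}$ gives $H_t(n\sqrt r)\ge\frac14p_{0,n}$. The second claim follows because $H_t$ is increasing.
\end{proof}

\subsection{Large deviations}

In this subsection, $w$ is $\beta$ times a Brownian motion under $\P$. Disjoint blocks are then independent, and blocks of equal length have the same law after scaling. The errors in \eqref{eq:add} do not have exponential moments of all orders, so we build control of the ends into the rate function. Set
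\begin{gather*}
\cG_n(a,\varepsilon):=\bigl\{w:|F_n-an|\le\varepsilon n,\ S_{0,n}^2\le\varepsilon n\bigr\},\\
I(a):=\sup_{\varepsilon>0}\,\inf_{n\ge1}\,-\tfrac1n\log_4\P(\cG_n(a,\varepsilon)),\qquad
\Lambda(q):=\sup_{a\in\mathbb R}\{-qa-I(a)\}.
\end{gather*}
The function $I$ is non-negative and lower semicontinuous, and it is infinite for $a<0$.

\begin{prop}[Rate function]\label{prop:ldp}
If $I(a)<\infty$ and $\varepsilon>0$, then
\begin{equation}\label{eq:ldlower}
\P(\cG_n(a,\varepsilon))\ge4^{-n(I(a)+\varepsilon)}\qquad\text{for all large }n .
\end{equation}
For $q>q_*$, the limit $\zeta(q)$ exists, is finite and equals $-\Lambda(q)$. For $q<q_*$, we have $\Lambda(q)=\infty$. Finally, $I$ is convex with compact sublevel sets, and $D(h)=1-I(h-\frac12)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} For small $\varepsilon'>0$, choose $K$ with $\P(\cG_K(a,\varepsilon'))\ge4^{-K(I(a)+\varepsilon')}$. Require that the first $\lfloor n/K\rfloor$ blocks of length $K$ lie in $\cG_K(a,\varepsilon')$ after scaling, and that $m_l\le1$ at the remaining scales. By \eqref{eq:concat}, this forces $|F_n-an|\le C\varepsilon'n+O(1)$ and $S_{0,n}=O(1)$. Independence now gives \eqref{eq:ldlower}, and hence
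\begin{equation}\label{eq:momlower}
\liminf_{n\to\infty}\tfrac1n\log_4\E[4^{-qF_n}]\ge\Lambda(q).
\end{equation}
In the same way, joining a block from $\cG_n(a,\varepsilon)$ to one from $\cG_n(a',\varepsilon)$ produces an element of $\cG_{2n}(\frac{a+a'}2,C\varepsilon)$. So $I$ is midpoint convex. Being lower semicontinuous, it is convex.

\textbf{Step 2.} Given $q\in\mathbb R$, $R>0$ and a real $\lambda>\Lambda(q)$, there are $\delta,C>0$ such that
\begin{equation}\label{eq:tame}
\E\bigl[4^{-qF_n};\,F_n\le Rn,\ S_{0,n}^2\le\delta n\bigr]\le C4^{\lambda n}\qquad\text{for all }n .
\end{equation}
Indeed, for each $a\in[0,R]$, pick a real $b<I(a)$ with $-qa-b<\lambda$. Then pick $\varepsilon$ so small that $-qa-b+|q|\varepsilon\le\lambda$ and $\P(\cG_n(a,\varepsilon))\le4^{-bn}$ for all $n$. Finitely many of the intervals $(a-\varepsilon,a+\varepsilon)$ cover $[0,R]$, and we let $\delta$ be the smallest of the corresponding $\varepsilon$.

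\textbf{Step 3.} For each $q>q_*$,
\begin{equation}\label{eq:apriori}
\E[4^{-qF_n}]\le C^n .
\end{equation}
This is trivial for $q\ge0$. For $q<0$, we use Borell's reverse hypercontractive inequality \cite{Bor}. It says that, for Brownian motions $W,W'$ with correlation $\rho$ and any functional $\Phi\ge0$,
\[
\bigl\|\E[\Phi(W')\mid W]\bigr\|_q\ge\|\Phi(W')\|_s\qquad\text{if }q<s<1\text{ and }\rho^2(1-q)\le1-s .
\]
Let $W$ and $W'$ be the increments of $B^0$ and of $\sigma B+\rho B^0$ after time $1$. Let $\Phi(z)=\Pb(\sigma B_1+z\ge0\text{ on }[0,T-1])$, so that the conditional expectation is $p(T)$. The exponent $s=1-\rho^2(1-q)$ is positive because $q>q_*$. As $0\le\Phi\le1$, we have $\|\Phi\|_s\ge(\E\Phi)^{1/s}$, and $\E\Phi$ is of order $T^{-1/2}$. Thus
\begin{equation}\label{eq:hyper}
\E[p(T)^q]\le CT^{-q/(2s)},
\end{equation}
which proves \eqref{eq:apriori}. By \eqref{eq:momlower}, it also shows that $\Lambda(q)<\infty$.

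\textbf{Step 4.} Fix $q>q_*$ and $\lambda>\Lambda(q)$. We remove the restrictions in \eqref{eq:tame}. Apply H\"older's inequality with \eqref{eq:mtail}, and with \eqref{eq:apriori} at a slightly larger multiple of $q$. For large $R$, this shows that the event $\{\sum_{l<n}m_l^2>Rn\}$ contributes at most $4^{\lambda n}$ to $\E[4^{-qF_n}]$.

Off this event, $\sum_{k\le n}(A^{0,n}_k)^2\le CRn$. Hence there are $i\in[1,\sqrt n]$ and $j\in[n-\sqrt n,n)$ at which $(A_i^{0,n})^2$ and $(A_j^{0,n})^2$ are at most $CR\sqrt n$. For large $n$, Lemma \ref{lem:additive} then gives
\[
F_n=F_{0,i}+F_{i,j}+F_{j,n}+O(\sqrt n),\qquad F_{i,j}\le CR(j-i),\qquad S_{i,j}^2=O(\sqrt n).
\]
Sum over the at most $n$ pairs $(i,j)$. The three blocks are independent, so we may use \eqref{eq:apriori} for the outer ones and \eqref{eq:tame} for the middle one. The result is $\E[4^{-qF_n}]\le4^{\lambda n+O(\sqrt n)}$. Together with \eqref{eq:momlower} and the monotonicity of $p(T)$, this proves $\zeta(q)=-\Lambda(q)$. In particular $\Lambda(0)=0$, so $I$ is somewhere finite and $\Lambda>-\infty$.

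\textbf{Step 5.} Let $q<q_*=-\beta^{-2}$, $z>1$ and $n=2k$. Let $\P'$ be the law of $w+\chi$, where $\chi(s)=z\sqrt n\,2^k(s\wedge4^{-k})$. Its relative entropy with respect to $\P$ is $\mathcal E=z^2n/(2\beta^2)$. We have $m_l(\chi)\le z\sqrt n\,2^{k-l}\mathbf 1_{\{l\ge k\}}$. So $\chi$ adds only $o(1)$ to $S_{0,n}$, and $\sum_lm_l(\chi)^2\le2z^2n$. For suitable $R=R(z)$, the event
\[
G=\bigl\{F_n\le Rn,\ \ S_{0,n}^2\le\sqrt n,\ \ w(4^{-k})-w(4^{-n})\ge(z-1)\sqrt n\,2^{-k}\bigr\}
\]
therefore satisfies $\P'(G)\to1$. The entropy inequality gives $\P(G)\ge\exp(-(\mathcal E+\log2)/\P'(G))$. On $G$, the constraint at time $4^{-k}$ alone gives $p_{0,n}\le e^{-(z-1)^2n/2}$. Comparing with \eqref{eq:tame}, we obtain
\[
\Lambda(q)\log4\ge\tfrac12|q|(z-1)^2-\tfrac12\beta^{-2}z^2 .
\]
Letting $z\to\infty$ shows that $\Lambda(q)=\infty$.

By convex duality, $I(a)=\sup_q\{-qa-\Lambda(q)\}$. Since $\Lambda$ is convex and lower semicontinuous, $\Lambda(q_*)$ is its limit from the right. The supremum may thus be restricted to $q>q_*$, which gives the formula for $D$. The sublevel sets of $I$ are compact because $\Lambda$ is finite near $0$.
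\end{proof}

\subsection{Covering and construction}\label{subsec:dim}

\begin{prop}[Upper bound]\label{prop:upper}
Almost surely, the following holds for all $a\in\mathbb R$. The set of $t\in[0,1]$ for which $a$ is a limit point of $F_n(w_t)/n$ is empty if $I(a)>1$, and has dimension at most $1-I(a)$ otherwise.
\end{prop}

\begin{proof}
On $\Omega_0$, the bounds \eqref{eq:Flip}, \eqref{G1} and \eqref{G2} give $|F_n(w_t)-F_n(w_s)|\le C$ whenever $|t-s|\le4^{-n}n^{-2}$. Fix rational numbers $q>q_*$ and $b$. By Markov's inequality, the expected number of points $s$ in a grid of this mesh with $qF_n(w_s)\le bn$ is at most $4^{n(1+b-\zeta(q))+o(n)}$. By the Borel--Cantelli lemma, the number itself almost surely obeys a bound of the same form.

If $a$ is a limit point at $t$ and $qa<b$, then $t$ is within one mesh of such a grid point for infinitely many $n$. These $t$ form a set which is empty if $1+b-\zeta(q)<0$, and of dimension at most $1+b-\zeta(q)$ otherwise. The infimum of this bound over rational $q>q_*$ and $b>qa$ is $1-I(a)$.
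\end{proof}

For the lower bound, we prescribe the backward wall block by block. The finest block at a time $t$ is independent of everything prescribed at sufficiently earlier times. This gives second moment estimates strong enough to treat all $a$ together.

\begin{prop}[Lower bound]\label{prop:lower}
Almost surely, for all $a$ with $I(a)<1$ and all non-empty open intervals $J\subseteq(0,1)$,
\[
\dim\{t\in J:\underline h_Y(t)=\overline h_Y(t)=\tfrac12+a\}\ge1-I(a).
\]
\end{prop}

\begin{proof}
It suffices to treat $a\in\mathcal A:=\{I\le b\}$ for a fixed $b\in(0,1)$. This is a compact interval, on which $I$ is continuous.

\textbf{Step 1.} For each $m\ge1$, choose a map $a\mapsto a^{(m)}$ from $\mathcal A$ to a finite subset of $\mathcal A$ which changes both $a$ and $I(a)$ by at most $1/m$. By \eqref{eq:ldlower}, there is $K^{(m)}$ with
\[
\P\bigl(\cG_{K^{(m)}}(a^{(m)},1/m)\bigr)\ge4^{-K^{(m)}(I(a)+2/m)}\qquad\text{for all }a\in\mathcal A .
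\]
Let $m(j)\uparrow\infty$, and put $K_j=K^{(m(j))}$, $G^a_j=\cG_{K_j}(a^{(m(j))},1/m(j))$ and $\pi^a_j=\P(G^a_j)$. We let $m(j)$ grow so slowly that $K_j=o(j)$, and that $(G^a_1,\dots,G^a_{j+1})$ takes at most $C(j+1)$ values as $a$ varies.

Fix $k\ge1$ and put $n_j=k+K_1+\dots+K_j$. Define
\[
E^a_j:=\bigl\{t\in[0,1]:2^{n_{i-1}}w_t(4^{-n_{i-1}}\,\cdot\,)\in G^a_i\text{ for }1\le i\le j\bigr\},\qquad
Z^a_j:=\frac{\mathbf 1_{E^a_j}}{\pi^a_1\cdots\pi^a_j},
\]
and $\mu^a_j(dt)=Z^a_j(t)\,dt$. The sets $E^a_j$ are compact by \eqref{eq:Flip}. Let $t\in(0,1)$ belong to $E^a:=\bigcap_jE^a_j$. Then \eqref{eq:concat} gives $F_{n_j}(w_t)/n_j\to a$ and $A_{n_j}(t)=o(\sqrt j)$. So $(n_j)$ is admissible for $t$, and on $\Omega_0$ both exponents of $Y$ at $t$ equal $\frac12+a$, by Proposition \ref{prop:local}.

\textbf{Step 2.} Put $\delta_j(a)^2=4^{-n_j}/(\pi^a_1\cdots\pi^a_{j+1})$. For each $\eta>0$,
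\begin{equation}\label{eq:delta}
\delta_j(a)\le C_\eta\,2^{-k}\,2^{-(n_j-k)(1-I(a)-\eta)},
\end{equation}
with $C_\eta$ independent of $a$, $j$ and $k$. For a signed measure $\mu$ on $[0,1]$, let $\|\mu\|_n^2=\sum_U\mu(U)^2$, where $U$ runs over the $4$-adic intervals of length $4^{-n}$.

Independence of the blocks gives $\E[Z^a_j(t)^2]=1/(\pi^a_1\cdots\pi^a_j)$. The increment $\Delta(t)=Z^a_{j+1}(t)-Z^a_j(t)$ is $Z^a_j(t)$ times a centred variable that depends only on the increments of $g$ over $[t-4^{-n_j},t]$. The increments of $g$ before $t-4^{-n_j}$ determine $Z^a_j(t)$, and they determine $\Delta(s)$ for $s\le t-4^{-n_j}$. Hence $\E[\Delta(s)\Delta(t)]=0$ when $|t-s|\ge4^{-n_j}$. Also $\E[\Delta(t)^2]\le4^{n_j}\delta_j(a)^2$. By the Cauchy--Schwarz inequality,
\[
\E\|\mu^a_{j+1}-\mu^a_j\|_n^2\le2\delta_j(a)^2\quad\text{for all }n,\qquad
\E\|\mu^a_j\|_{n_j}^2\le\delta_j(a)^2 .
\]
Consider the inequalities
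\begin{equation}\label{eq:allgood}
\|\mu^a_{j+1}-\mu^a_j\|_n\le n_j^2\delta_j(a)\quad(0\le n\le n_j),\qquad\|\mu^a_j\|_{n_j}\le n_j^2\delta_j(a).
\end{equation}
For each $j$, there are at most $Cn_j^2$ distinct ones as $a$ varies, and each fails with probability at most $2n_j^{-4}$. So, with probability at least $1-C/k$, they hold for all $j\ge0$ and all $a\in\mathcal A$. Almost surely, this happens for arbitrarily large $k$.

\textbf{Step 3.} Given $J$, take such a $k$. Let $a\in\mathcal A$ and $0<2\eta<1-b$. By \eqref{eq:delta} and \eqref{eq:allgood}, the masses of the $\mu^a_j$ are bounded. Let $\mu^a$ be a weak limit point, which is supported on $E^a$. If $U\subseteq J$ is a fixed closed $4$-adic interval and $k$ is large, then
\[
\mu^a(U)\ge|U|-\sum_{j\ge0}n_j^2\delta_j(a)\ge|U|-Ck^22^{-k}>0 .
\]
Summing \eqref{eq:allgood} also gives $\|\mu^a_i\|_{n_j}^2\le C4^{-n_j(1-I(a)-2\eta)}$ for all $i\ge j$. Therefore
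\[
(\mu^a\otimes\mu^a)\bigl(|s-t|<4^{-n_j}\bigr)\le3C\,4^{-n_j(1-I(a)-2\eta)} .
\]
Since $n_{j+1}/n_j\to1$ and $\eta$ is arbitrary, $\iint|s-t|^{-d}\mu^a(ds)\mu^a(dt)<\infty$ for every $d<1-I(a)$. Frostman's criterion gives $\dim(E^a\cap J)\ge1-I(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
By Proposition \ref{prop:ldp}, $\zeta$ exists and $D(h)=1-I(h-\frac12)$. Since $\Lambda(0)=0$, there is $a_0$ with $I(a_0)=0$. Thus $D$ has maximum $1$, the set $\{D\ge0\}$ is a compact interval $[h_-,h_+]$, and $D>0$ in its interior.

Propositions \ref{prop:local}, \ref{prop:upper} and \ref{prop:lower} prove (ii) and (iii) for $(Y,H)$ on $(0,1)$, and Brownian scaling extends them to $(0,\infty)$. By Theorem \ref{thm:clock}, the pairs $(L,V)$ and $(Y,H)$ have the same exponents at every $t\in\cR$. The remaining times are countable, so (ii) and (iii) hold for every stable solution.

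It remains to locate $h_\pm$. As $\zeta(2)=\inf_a\{2a+I(a)\}<1$, there is $a<\frac12$ with $I(a)<1$. Hence $h_-<1$. Next, $\frac12=\zeta(1)\le a_0+I(a_0)=a_0$. The interval $\{I<\infty\}$ is unbounded above, because $\Lambda(q)=\infty$ for $q<q_*$. By convexity, $I<1$ just to the right of $a_0$, so $h_+>1$. Finally, every $h\in(h_-,h_+)$ occurs as an exponent of $Y$, which is locally H\"older continuous of order $\frac12+\varepsilon(\rho)$ by Proposition \ref{prop:regular}. Hence $h_->\frac12$.
\end{proof}

\section{Conditioned paths and the stability condition}\label{sec:aux}

We finish with the two proofs postponed from Section \ref{sec:clock}.

\subsection{Brownian motion above a wall}

\begin{proof}[Proof of Lemma \ref{lem:wall}]
Choose countably many times whose points are dense in the finite part of the graph of $w$. For a continuous path, the constraints at these times imply all the others. The conditioning event is thus a decreasing limit of finite-dimensional events, and it suffices to prove monotonicity and log-concavity in finite dimensions.

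(i) The joint density of $x+B$ at finitely many times, restricted to a product of half-lines, is log-supermodular. It therefore satisfies the FKG inequality \cite{KR}: increasing functions are positively correlated. Raising $x$ or $w$ multiplies this density by an increasing function, and so increases the law stochastically. The same argument applies to conditioned Brownian bridges, whose laws are also increasing in the terminal point.

(ii) Let $\delta=|x-x'|\vee\|w-w'\|_\infty$. By (i), $\Pb^T_{x',w'}$ lies between $\Pb^T_{x-\delta,w-\delta}$ and $\Pb^T_{x+\delta,w+\delta}$. These are the translates of $\Pb^T_{x,w}$ by $\mp\delta$, so the quantile coupling has the required property.

(iii) Log-concavity follows from Pr\'ekopa's theorem \cite{Pre} that marginals of log-concave functions are log-concave. In particular, $Q_T(x,w)$ is continuous in $x$ on the open half-line where it is defined. So $\sup(w-B)$ has no atom at $x$.

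(iv) Write $\mu(s)=\Eb^T_{0,w}[Z_s^+]$ and $a=w^*(4s)+2\sqrt s$. If $4s\ge T$, then $Z$ is dominated by $a+B$ conditioned to stay above $w^*(4s)$ on $[0,T]$. This event has probability at least $\frac12$, so $\mu(s)\le a+2\sqrt s$.

If $4s<T$, condition on $Z_{4s}=y$. On $[0,4s]$, the path is then dominated by a bridge from $a$ to $a+y^+$ conditioned to stay above $w^*(4s)$. This event has probability at least $1-e^{-2}\ge\frac12$, so
\[
\mu(s)\le\tfrac14\mu(4s)+w^*(4s)+4\sqrt s .
\]
Iterating until the first case applies gives the claim.
\end{proof}

\subsection{Stability of solutions}

The second part of the next proof is a version at stopping times of an observation in \cite[Prop.~1.2]{HLS} and \cite[Sec.~3]{LS}.

\begin{proof}[Proof of Lemma \ref{lem:stable}]
We may assume $\alpha>0$. Every solution satisfies $\Delta L_t=\nu_{t-}([0,\alpha\Delta L_t])$, and
\[
\nu_t((0,\alpha x])=\nu_{t-}\bigl([0,\alpha(\Delta L_t+x)]\bigr)-\Delta L_t .
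\]
Under the minimal jump rule, the first identity shows that the infimum is not attained. The right-hand side is therefore less than $x$ for arbitrarily small $x>0$, which is \eqref{eq:stable}.

Now let $L$ be adapted, and pass to the usual augmentation of the filtration. For fixed $x$, the process $\nu_t((0,x))$ is adapted and right-continuous on $t>0$. For rational $\eta>0$, the set of $(t,\omega)$ with $t>0$ and $\alpha\nu_t((0,x))\ge x$ for all rational $x\in(0,\eta)$ is thus optional. If it is not evanescent, the optional section theorem provides a stopping time $T$, finite with positive probability, whose graph lies in this set.

On $\{T<\infty\}$, put $d_r=f(T+r)-f(T)$. By right-continuity, $d_r\le\eta/2$ for small $r$. For all small $r$, \eqref{eq:balance} then gives
\[
\alpha(L_{T+r}-L_T)\ge\Eb\bigl[(d_r-B_r)\wedge\eta\bigr]\ge d_r-\Eb(-B_r-\eta/2)^+\ge d_r-r .
\]
This says that $g(T+r)-g(T)\le r$ for all small $r$. By the strong Markov property of $B^0$, that event has probability zero, a contradiction. Hence \eqref{eq:stable} holds almost surely at all $t>0$.
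\end{proof}

\end{document}
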